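\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title[Differentiability of the dimer entropy]
{Differentiability of the entropy of bipartite dimer models in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

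\begin{document}

\begin{abstract}
We prove that the entropy of the dimer model on $\Z^d$ is a continuously
differentiable function of the mean current in the interior of its domain, for
every $d$. More generally, on a connected periodic bipartite graph, planar or
not, the only possible interior singularities are conical points at integer
currents. The proof reroutes a line of flux along alternating paths and counts
the outcomes. It uses neither determinants nor reflection positivity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The result}
Let $\Gamma$ be a connected, locally finite bipartite graph with colour classes
$A$ and $B$. Multiple edges are allowed. Suppose that $\Z^d$ acts freely on
$\Gamma$, preserving the colours and with finitely many orbits, and let $w>0$ be
an invariant weight on the edges. We assume that there is an invariant function
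$q$ on the edges with
\begin{equation}\label{q}
q>0,\qquad \sum_{e\ni u}q(e)=1\quad\text{for every vertex }u.
\end{equation}
This holds for regular graphs. In general it says that each edge belongs to some
invariant perfect matching.

Fix sets $A_0,B_0,E_0$ of representatives for the orbits of vertices and edges.
By \eqref{q}, $|A_0|=|B_0|$. The \emph{position} of a vertex $u$ is the vector
$\bar u\in\Z^d$ with $u-\bar u\in A_0\cup B_0$. An edge $e$ has endpoints
$a_e\in A$, $b_e\in B$ and displacement $\delta(e)=\bar b_e-\bar a_e$. For an
invariant probability measure $\mu$ on perfect matchings, with entropy $H(\mu)$
per fundamental domain, set
$$
s(\mu)=\sum_{e\in E_0}\mu(e\in M)\,\delta(e),\qquad
\cF(\mu)=H(\mu)+\sum_{e\in E_0}\mu(e\in M)\log w(e).
$$
The \emph{mean currents} $s(\mu)$ fill a polytope $\cN\subset\R^d$. The (weighted)
\emph{entropy} and the \emph{pressure} in the field $h\in\R^d$ are
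$$
\ent(s)=\max\{\cF(\mu):s(\mu)=s\},\qquad
P(h)=\max_{s\in\cN}\,[\ent(s)+h\cdot s].
$$
The convex function $-\ent$ is also called the surface tension. Its
subdifferential at $s$ is
$$
\cK(s)=\{h\in\R^d:\ P(h)=\ent(s)+h\cdot s\}.
$$
For $s\in\inte\cN$ this set is nonempty, compact and convex, and it is a single
point exactly when $\ent$ is differentiable at $s$. Our main result is the
following.

\begin{theorem}\label{main}
Let $s\in\inte\cN$. Either $\ent$ is differentiable at $s$, or $s\in\Z^d$ and
$\cK(s)$ has nonempty interior. In particular, $\ent$ is of class $C^1$ on
$\inte\cN\setminus\Z^d$.
\end{theorem}

The second alternative describes a gaseous phase. It does occur, already for
planar graphs \cite{KOS}, so the exceptional points cannot be omitted in general.
The hypercubic lattice has none of them.

\begin{corollary}\label{cubic}
Consider dimers on the lattice $\Z^d$, with uniform weights or with any positive
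weights invariant under even translations. Define the mean current as the expected
position of the partner of the origin. Then $\ent$ is of class $C^1$ on
$\{|s_1|+\dots+|s_d|<1\}$.
\end{corollary}

\subsection{Limit shapes and stiffness}
For domino tilings of the plane, Cohn, Kenyon and Propp \cite{CKP} computed $\ent$
and proved that it governs the limit shape. Kenyon, Okounkov and Sheffield
\cite{KOS} treated all periodic planar bipartite graphs. They identified $P$ with
the Ronkin function of a Harnack curve, and for planar graphs Theorem~\ref{main}
follows from their description.

Without planarity no such formula is available. Chandgotia, Sheffield and Wolfram
\cite{CSW} proved a large deviation principle for dimers on $\Z^3$. They showed
that $\ent$ is continuous, and strictly concave away from the edges of the
octahedron of currents. Strict concavity gives differentiability of $P$. The dual
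question, whether $\ent$ is differentiable, has to our knowledge remained open for
$\Z^d$ in every dimension $d\ge3$. The other results we know beyond the planar
case concern special regimes. Giuliani, Renzi and Toninelli \cite{GRT} treat weak
non-planar perturbations in two dimensions. Kenyon and Wolfram \cite{KW} solve a
limit of large multiplicity. Reflection positivity gives uniformly positive monomer
correlations and macroscopic loops at zero current \cite{Ta,QT,KTW}.

Corollary~\ref{cubic} allows one to write the Euler--Lagrange equation for the
limit shapes of \cite{CSW}. These are divergence-free fields $g$ that maximize
$\int\ent(g)$ with given boundary flux. On an open set where $g$ takes values in a
compact subset of the open octahedron, the variations $g+t\operatorname{curl}\phi$
give
$$
\operatorname{div}g=0,\qquad \operatorname{curl}\big(\nabla\ent(g)\big)=0
$$
in the sense of distributions.

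A second consequence concerns the torus $\Gamma_L=\Gamma/L\Z^d$ with the weights
$w_h(e)=w(e)e^{h\cdot\delta(e)}$. A perfect matching $M$ of $\Gamma_L$ has an
integer \emph{winding vector} $\omega(M)=L^{-1}\sum_{e\in M}\delta(e)$. The Coulomb
phase picture \cite{HKMS} predicts that its variance has order $L^{d-2}$. We obtain
the lower bound in every direction, after averaging over an arbitrarily short
segment of fields.

\begin{corollary}\label{stiff}
Let $s\in\inte\cN\setminus\Z^d$ and $h=-\nabla\ent(s)$. For every $\xi\ne0$,
$$
\liminf_{L\to\infty}\ L^{2-d}\int_{-1}^1\Var_{L,h+t\xi}(\xi\cdot\omega)\,dt>0.
$$
\end{corollary}

We do not obtain a modulus of continuity for $\nabla\ent$. Its smoothness remains
open.

\subsection{Relation to correlation inequalities and outline of the paper}
The main difficulty is to exclude \emph{ridges}, that is, sets $\cK(s)$ whose
dimension lies strictly between $0$ and $d$. A ridge would describe a layered
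phase. A line of flux would pay a positive price for crossing the layers and would
move along them for free. Such a line should then gain entropy by making long
detours between crossings, as in Ornstein--Zernike theory \cite{CI}, and this gain
would contradict the price. However, a matching does not tell us where one added
line runs, so different detours might produce the same matching. We overcome this
by using the integrality of flux. The flux through a tall box is, with high
probability, determined by the dimers on its sides. An added line changes it by
one and so reveals its position.

Exchanging dimers along paths in a pair of matchings is classical. Infinite paths
with a drift are exploited in \cite{CSW}, following the cluster swapping of
\cite{Sh}. Lemma~\ref{glue} is a variant of an inequality of Jerrum, Sinclair and
Vigoda \cite{JSV}. The use of translations to bound monomer correlations goes back
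to \cite{KRS}, and the convergence of the pressure on transitive graphs is proved
in \cite{ACFK}. Inequality \eqref{simon} is of Simon--Lieb type \cite{Si,Li}; such
inequalities for dimers appear in \cite{GCI}. The arithmetic step in
Section~\ref{secfinal} is in the spirit of \cite{LSM,Os}. We prove all the versions
that we need.

Section~\ref{secholes} introduces matchings with holes and states an a priori
bound. Section~\ref{secconf} contains the rerouting argument. In
Section~\ref{secfinal} we deduce the results above, and in Section~\ref{secbound}
we prove the a priori bound.

\section{Matchings with holes}\label{secholes}

\subsection{Extending a Gibbs measure}
An \emph{equilibrium state} for $h$ is an invariant measure that maximizes
$\cF(\mu)+h\cdot s(\mu)$. We use the following standard facts about subshifts of
finite type \cite{Ru}. Entropy is upper semicontinuous, and the variational
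principle holds. Almost every ergodic component of an equilibrium state is an
equilibrium state. By the Lanford--Ruelle theorem \cite{LR}, an equilibrium state
is \emph{Gibbs}: given the dimers not contained in a finite vertex set, the
remaining dimers have law proportional to their weight. This property is the same
for $w$ and $w_h$, because $\sum_e\delta(e)$ over a finite matching depends only on
the vertices it covers.

The \emph{holes} of a matching are its uncovered vertices. A matching is
\emph{closable} if it arises from a perfect matching by replacing a finite subset
$F$ with a finite set $F'$. Let $\mu$ be Gibbs. For fixed $F,F'$, transport
$\mu|_{\{M\supset F\}}$ by this replacement and multiply by $w(F')/w(F)$, where
$w(F)=\prod_{e\in F}w(e)$. By the Gibbs property these measures agree on overlaps.
They therefore define a $\sigma$-finite extension $\hat\mu$ of $\mu$ to all
closable matchings.

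We will use the following rule without further comment. \emph{An injective
measurable map that changes finitely many edges in a tuple of closable matchings
transports a product of such extensions, with density equal to the ratio of the
total weights.} To see this, split the domain into the countably many sets on which
the change is constant.

For $a\in A$ and $b\in B$, define
$$
G^\mu(a,b)=\hat\mu(\text{the holes are }a,b),\qquad
G_h^\mu(a,b)=G^\mu(a,b)\,e^{-h\cdot(\bar b-\bar a)}.
$$
Thus $G^\mu_h$ is the same quantity computed with the weights $w_h$. On the torus,
let $Z_{L,h}$ be the partition function and $P_L(h)=L^{-d}\log Z_{L,h}$. Let
$G_{L,h}(a,b)$ be the partition function with holes $a,b$, divided by $Z_{L,h}$.

\begin{proposition}[A priori bound]\label{apriori}
For every $h$ we have $P_L(h)\to P(h)$. There is a constant $C$, locally bounded in
$h$, such that
$$
G_{L,h}(a,b)\le C,\qquad G^\mu_h(a,b)\le C
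$$
for all $a,b,L$ and every equilibrium state $\mu$ for $h$.
\end{proposition}

The proof is given in Section~\ref{secbound}.

\subsection{Exchanges}
Given matchings $M,N$, orient the edges of $M\setminus N$ from $A$ to $B$ and those
of $N\setminus M$ from $B$ to $A$. The components of $M\triangle N$ become directed
cycles and paths. A path can start only at a hole of $N$ in $A$ or a hole of $M$ in
$B$. It can end only at a hole of $N$ in $B$ or a hole of $M$ in $A$. To
\emph{exchange} a set of edges is to move each of them to the other matching. We
use three operations.
\begin{itemize}
\item[(E1)] Exchange a finite component. If it is a path, each of its two end holes
passes to the other matching.
\item[(E2)] Let $g$ be an edge of a path that starts at the hole $u$. Delete $g$ and
exchange the part between $u$ and $g$. The hole $u$ passes to the other matching,
$M$ gains the hole $b_g$, and $N$ gains the hole $a_g$. If the path ends at $u$
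instead, then $M$ gains $a_g$ and $N$ gains $b_g$.
\item[(E3)] Let $e$ precede $f$ on a component. Delete both and exchange the part
between them. Then $M$ gains the holes $a_e,b_f$ and $N$ gains the holes $a_f,b_e$.
\end{itemize}
The exchanged part is empty or is a component of the new symmetric difference. So
each operation can be undone once we know $u$ (in (E1), a vertex of the component),
the deleted edges, and the matchings they came from. The total weight changes only
by the weights of the deleted edges.

\subsection{Alternating paths}
For a perfect matching $M$, write $M(x)$ for the partner of $x$. Let $D_M$ be the
directed graph on $A$ with an arc from $x$ to $x'$ for each edge outside $M$ that
joins $M(x)$ to $x'$. To \emph{flip} a simple path $x_0,\dots,x_m$ of $D_M$ is to
remove the dimers at these vertices and to add the edges of its arcs. The result
has the holes $x_0$ and $M(x_m)$.

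A second perfect matching $N$ defines a bijection $T_N(x)=N(M(x))$ of $A$. Its
nontrivial orbits are cycles or bi-infinite paths of $D_M$, and they correspond to
the components of $M\triangle N$.

\begin{lemma}\label{reach}
Let $M$ be a random perfect matching and $X\subset A$ a random nonempty set, with
invariant joint law. Almost surely, every vertex of $A$ has a path to $X$ in $D_M$.
\end{lemma}

\begin{proof}
Let $X'$ be the set of vertices of $A$ without such a path. All neighbours of
$M(X')$ lie in $X'$. Let each $b\in M(X')$ send the mass $q(e)$ along each incident
edge $e$. By \eqref{q}, each such $b$ sends mass one, and each vertex of $X'$
receives at most one. The sets $X'$ and $M(X')$ have the same intensity, so almost
surely each vertex of $X'$ receives exactly one. Hence all neighbours of $X'$ lie
in $M(X')$. Since $\Gamma$ is connected and $X'\ne A$, the set $X'$ is empty.
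\end{proof}

\section{The confinement theorem}\label{secconf}

For a vertex set $S$, let $\partial S$ be the set of edges with exactly one
endpoint in $S$.

\begin{definition}
An invariant Gibbs measure $\mu$ is \emph{confining at $h$} if each $a\in A_0$ lies
in a finite vertex set $S$ such that
$$
\sum_{e\in\partial S}w_h(e)\,G^\mu_h(a,b_e)<\tfrac12 .
$$
\end{definition}

\begin{theorem}[Confinement]\label{conf}
Let $s\in\inte\cN$, and suppose that $\cK(s)$ contains more than one point. Then
some $h\in\cK(s)$ has an equilibrium state which is confining at $h$.
\end{theorem}

The proof is by contradiction and runs as follows.
\begin{itemize}
\item Two points of $\cK(s)$ define a vertical direction. Comparison with a state
of slightly different current gives alternating paths that rise by $n$ at a cost of
at most $e^{2\eps n}$.
\item If confinement fails, there are nearly horizontal detours of size at most
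$R=e^{\beta n}$, with total weight at least $cR^{1/2}$.
\item We alternate rises and detours, and flip the resulting path in a typical
matching.
\item A flux test recovers the positions of the rises from the flipped matching, up
to $n^C$ choices.
\item With $2d+1$ detours we obtain more matchings with two holes than
Proposition~\ref{apriori} permits.
\end{itemize}

We fix the following numbers, which depend only on $d$:
\begin{equation}\label{param}
k=2d+1,\quad t=\frac1{4d},\quad \theta=\frac1{100k},\quad
\beta=\frac{t\theta}{2d},\quad \eps=\frac{\beta}{8(k+1)} .
\end{equation}
The integer $n$ will tend to infinity, and $R=\lfloor e^{\beta n}\rfloor$. In this
section, positive constants $c,C$ may depend on $\Gamma$, on $w$ and on the objects
chosen in Lemma~\ref{rising}, but not on $n$.

\subsection{Orbits with a drift}
Let $(M,N)$ have an invariant law. The \emph{view} from $x\in A$ is the translate
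of $(M,N,x)$ by $-\bar x$. The \emph{reference measure} on views is the product of
the law of $(M,N)$ with counting measure on $A_0$. Since $T_N$ is an equivariant
bijection, passing from $x$ to $T_Nx$ preserves the reference measure. By the
ergodic theorem every orbit almost surely has a \emph{drift}
$$
V=\lim_{m\to\infty}\frac1m\big(\overline{T_N^mx}-\bar x\big).
$$
The integral of $V$ for the reference measure is the mean current of $M$ minus that
of $N$.

Replacing $w$ by $w_{h^*}$ translates all fields by $-h^*$, so it does not affect
Theorem~\ref{conf}.

\begin{lemma}\label{rising}
After such a replacement, there are vectors $\xi,h'$, a number $\kappa>0$ and
measures $\mu,\mu'$ with the following properties. The segment $[0,\xi]$ lies in
$\cK(s)$. The measure $\mu$ is ergodic and is an equilibrium state for every field
in $[0,\xi]$. The measure $\mu'$ is an equilibrium state for $h'$. With positive
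$\mu\otimes\mu'$-probability some orbit is \emph{rising}, meaning that
\begin{equation}\label{rise}
\xi\cdot V\ge\kappa,\qquad -h'\cdot V\le\eps\,\xi\cdot V .
\end{equation}
\end{lemma}

\begin{proof}
Choose $v$ such that $h\cdot v$ is not constant on $\cK(s)$. For small $\tau>0$
choose $h_\tau\in\cK(s-\tau v)$. Monotonicity of the subdifferential gives
$h_\tau\cdot v\le h\cdot v$ for all $h\in\cK(s)$. Since $s$ is interior, $h_\tau$
converges to some $h^*\in\cK(s)$ along a sequence $\tau\to0$. Normalize so that
$h^*=0$. Then there is $\xi\in\cK(s)$ with $\xi\cdot v>0$.

Fix $\tau$ such that $h'=h_\tau$ satisfies $(\eps\xi+h')\cdot v>0$. Let $\mu_0$ and
$\mu'$ attain $\ent(s)$ and $\ent(s-\tau v)$. Under $\mu_0\otimes\mu'$ the integral
of $V$ is $\tau v$. Hence $(\eps\xi+h')\cdot V>0$ with positive probability.

By (E3) and Proposition~\ref{apriori}, the probability that $x'$ comes after $x$ on
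an infinite orbit is at most $Ce^{-h'\cdot(\bar x'-\bar x)}$. There are $O(m^d)$
possible values of $T_N^mx$, so $h'\cdot V\le0$ almost surely. Consequently
$(\eps\xi+h')\cdot V>0$ implies $\xi\cdot V>0$, and \eqref{rise} has positive
probability for some $\kappa>0$.

Finally, choose an ergodic component $\mu$ of $\mu_0$ for which this remains true
and which is an equilibrium state for $0$ and for $\xi$. By convexity of $P$, it is
one for the whole segment.
\end{proof}

Define the \emph{height} of a vertex by $z(u)=\xi\cdot\bar u$, and write $G=G^\mu$.
Proposition~\ref{apriori}, applied to the fields $0$, $\xi$ and $h'$, gives
\begin{equation}\label{decay}
G(a,b)\le C\min\{1,e^{z(b)-z(a)}\},\qquad
G^{\mu'}(a,b)\le Ce^{h'\cdot(\bar b-\bar a)} .
\end{equation}
In particular, for any two edges $e,f$,
\begin{equation}\label{loop}
G(a_e,b_f)\,G(a_f,b_e)\le Ce^{-|z(a_e)-z(a_f)|}.
\end{equation}
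\emph{For the rest of this section we assume that $\mu$ is not confining at $t\xi$.}

\subsection{Detecting a line of flux}
For $1\le i\le k$ and $p\in\Z^d$, define a slab and a box by
$$
\Sigma_i=\{u:\ n/4\le z(u)-in\le 3n/4\},\qquad
U_{i,p}=\{u\in\Sigma_i:\ |\bar u-p|\le n^2\}.
$$
Let $U=U_{i,p}$. An edge of $\partial U$ is a \emph{bottom}, \emph{top} or
\emph{side} edge according as its outer endpoint lies below, above or in
$\Sigma_i$. For a matching $M$, let $\sigma(M)$ be the set of its side edges. Let
$\Phi(M)$ be the number of its bottom edges with $a_e\in U$, minus the number with
$b_e\in U$. For each set $\sigma$ of side edges, let $\varphi(\sigma)$ be a most
likely value of $\Phi$ under $\mu$ given $\sigma(M)=\sigma$. If this condition has
probability zero, choose $\varphi(\sigma)$ arbitrarily. We call $U$
\emph{anomalous for $M$} if $\Phi(M)\ne\varphi(\sigma(M))$. This depends only on
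$M\cap\partial U$.

\begin{lemma}\label{test}
We have $\mu(U\text{ is anomalous})\le n^Ce^{-n/4}$.
\end{lemma}

\begin{proof}
Fix $\sigma$, and let $M,N$ be independent samples of
$\mu(\,\cdot\mid\sigma(M)=\sigma)$. The conditional probability of an anomaly is at
most $\PP(\Phi(M)\ne\Phi(N))$. The set $M\triangle N$ has no side edges. A path
through $U$ between two bottom edges contributes zero to $\Phi(M)-\Phi(N)$. So if
the fluxes differ, some path runs through $U$ between a bottom edge and a top edge.
Applying (E3) to it does not change the side edges. Put
$$
X_\sigma(a,b)=
\frac{\hat\mu(\text{the holes are }a,b\text{ and }\sigma(M)=\sigma)}
{\mu(\sigma(M)=\sigma)} .
$$
The conditional probability is then at most
$$
\min\Big\{1,\ C\sum_{e,f}X_\sigma(a_e,b_f)X_\sigma(a_f,b_e)\Big\}
\le C\sum_{e,f}\sqrt{X_\sigma(a_e,b_f)X_\sigma(a_f,b_e)},
$$
where one of $e,f$ is a bottom edge and the other is a top edge. The mean of
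$X_\sigma(a,b)$ over $\sigma$ is at most $G(a,b)$. The Cauchy--Schwarz inequality
and \eqref{loop} finish the proof.
\end{proof}

\subsection{Two sources of detours}
We distinguish two cases.
\begin{itemize}
\item[] \textbf{Case I.} Under $\mu\otimes\mu$ there is an infinite orbit with
positive probability.
\item[] \textbf{Case II.} Under $\mu\otimes\mu$ all orbits are almost surely finite.
\end{itemize}
In Case I the detours will be segments of infinite orbits. In Case II they will be
supplied by the following lemma.

\begin{lemma}\label{caseII}
In Case II the following statements hold.
\begin{enumerate}
\item For $\hat\mu\otimes\hat\mu$-almost every pair $(M,N)$, all components of
$M\triangle N$ are finite.
\item For a set $F$ of at most $2k+2$ vertices,
$\hat\mu(\text{the hole set is }F)\le C$.
\item There is $a_*\in A_0$ such that, for large $n$,
$$
\sum_{y\in Y}G(a_*,y)\ge cR^{1/2},\qquad
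Y=\{y\in B:\ R/2\le|\bar y|\le R,\ |z(y)|\le\theta n\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The existence of an infinite component is unaffected by finite changes, which
gives (1).

Write $Z(F)$ for the mass in (2). It vanishes unless $F$ has equally many vertices
of each colour. Fix $a\in F\cap A$. Pair a matching with hole set $F$ with a sample
of $\mu$, and apply (E1) to the path ending at $a$. This gives
$$
Z(F)\le\sum_{b\in F\cap B}G(a,b)\,Z(F\setminus\{a,b\}),
$$
and (2) follows by induction.

Let $a_*$ be a vertex at which the confinement condition at $t\xi$ fails for every
finite set. Apply this to the balls with integer radii between $0.6R$ and $0.9R$.
Each edge lies in boundedly many of their boundaries, so
$$
\sum_{R/2\le|\bar y|\le R}G(a_*,y)\,e^{-tz(y)}\ge cR .
$$
By \eqref{decay} and \eqref{param}, the terms with $z(y)>\theta n$ contribute at
most $CR^de^{-t\theta n}=o(1)$. The terms with $z(y)<-2d\log R$ contribute $O(1)$.
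The remaining terms have $y\in Y$ and $e^{-tz(y)}\le R^{2dt}=R^{1/2}$. This
proves (3).
\end{proof}

For each $y\in B$ we fix a neighbour $a(y)$.

\subsection{The zigzag walk}
Sample $M$ from $\mu$. A \emph{rising guide} is a sample $N$ of $\mu'$, conditioned
given $M$ on the existence of a rising orbit. The conditioning event has a constant
positive probability given $M$, because $\mu$ is ergodic. The law of $(M,N)$ is
therefore invariant and bounded by $C\,\mu\otimes\mu'$. In Case I we define a
\emph{level guide} in the same way, as a sample of $\mu$ conditioned on the
existence of an infinite orbit. All guides are independent given $M$.

A \emph{move} from a vertex of $A$ first follows a shortest path in $D_M$ to a
target set, with ties broken equivariantly. This \emph{access path} exists by
Lemma~\ref{reach}. From its endpoint $x$, the move continues with a \emph{main
part}. There are three kinds of moves.
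\begin{itemize}
\item A \emph{rise} uses a new rising guide $N$. Its target is the union of the
rising orbits. Its main part consists of $\lfloor n/(\xi\cdot V)\rfloor$ steps of
$T_N$. It is \emph{regular} if
$$
|\overline{T_N^jx}-\bar x-jV|\le\eta n\qquad\text{for all }0\le j\le n/\kappa .
$$
Here $\eta>0$ is fixed so that $2\eta|\xi|\le\theta$ and $2\eta|h'|\le\eps$.
\item In Case I, a \emph{detour} with parameter $m\in\{1,\dots,R\}$ uses a new
level guide $N$. Its target is the union of the infinite orbits. Its main part
consists of $m$ steps of $T_N$. It is \emph{regular} if the height stays within
$\theta n$ of $z(x)$.
\item In Case II, a \emph{detour} with parameter $y\in Y$ has the target
$a_*+\Z^d$. Its main part is a jump from $x=a_*+p$ to $a(y)+p$. It is always
regular.
\end{itemize}
Fix $a_0\in A_0$ and a list of $k$ parameters. Starting from $a_0$, perform in order
$$
\text{rise }0,\ \text{detour }1,\ \text{rise }1,\ \dots,\
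\text{detour }k,\ \text{rise }k .
$$
This walk stays within distance $C_1R$ of the origin whenever its access paths have
bounded length, for a fixed $C_1$ and large $n$. From now on we consider only the
boxes $U_{i,p}$ with $|p|\le C_1R$. They and their boundary edges lie in
$\Lambda=\{u:|\bar u|\le2C_1R\}$.

\begin{lemma}\label{success}
There are constants $\ell_1,\dots,\ell_{2k+1}$ such that, for large $n$ and every
list of parameters, the following event has probability at least $1/2$. All moves
are regular, the $j$-th access path has length at most $\ell_j$ for each $j$, and
no box is anomalous for $M$.
\end{lemma}

We call this event \emph{success}.

\begin{proof}
By Lemma~\ref{test}, some box is anomalous with probability at most
$R^dn^Ce^{-n/4}=o(1)$.

We treat the moves inductively. Restrict to the event that the first $j-1$ moves
satisfy the stated conditions. Suppose that the view of $M$ from the start of move
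$j$ has law at most $\gamma_j$ times the reference measure, with $\gamma_j$
independent of $n$ and of the parameters. This holds with $\gamma_1=1$. The new
guide is independent of the past given $M$, so the bound also holds jointly with
this guide. By Lemma~\ref{reach} we can choose $\ell_j$ such that the access path
is longer than $\ell_j$ with probability less than $1/(10k)$.

Passing to the end of an access path of length at most $\ell_j$ is an equivariant
map with boundedly many preimages. By mass transport, it multiplies the bound on
the law of the view by a constant. For the reference measure, a rise is irregular
with probability $o(1)$ by the ergodic theorem. By (E3) and \eqref{loop}, a detour
in Case I is irregular with probability at most $CR^de^{-\theta n}=o(1)$, uniformly
in $m$. So move $j$ is irregular with probability $o(1)$.

Each main part is an equivariant injection on its target set. For a rise this
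holds because $V$ is constant along orbits. Hence we obtain a constant
$\gamma_{j+1}$, and the induction continues. The total probability of failure is
at most $(2k+1)/(10k)+o(1)<1/2$.
\end{proof}

On success, each move contributes an error of at most $\theta n+O(1)$ to the
height. For large $n$ we therefore have the following picture:
\begin{equation}\label{geometry}
\begin{gathered}
\text{detour $i$ and both adjacent access paths lie in }\{|z-in|\le n/20\},\\
\text{the main part of rise $i$ lies in }\{-n/20\le z-in\le n+n/20\}.
\end{gathered}
\end{equation}
Each rise has diameter $O(n)$. Only the main part of rise $i$ comes near $\Sigma_i$.

\subsection{Flipping the walk}
Assume success. From a concatenation of simple paths, called \emph{pieces}, we can
extract a simple path with the same endpoints that uses at most one segment of each
piece. Follow the first piece until it meets a later one, switch to the last piece
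through that vertex, and repeat. We take the access paths and the main parts as
pieces.

In Case I this gives one simple path from $a_0$ to the final vertex $x_k$. In
Case II we apply the procedure between consecutive jumps. This gives paths from
$a_i$ to $x_i$ for $0\le i\le k$, where jump $i$ goes from $x_{i-1}$ to $a_i$.
These paths are disjoint. Consecutive ones are at distance at least $R/3$, and the
others are separated by \eqref{geometry}. In both cases, let $M^*$ be the result of
flipping the extracted paths, and put $b_i=M(x_i)$ whenever $x_i$ is defined. The
holes of $M^*$ are $a_0,b_k$ in Case I, and $a_0,b_0,\dots,a_k,b_k$ in Case II.

The \emph{record} $r$ of the construction consists of:
\begin{itemize}
\item the access paths and the endpoints of all main parts;
\item the endpoints of the extracted segments, with the pieces they come from;
\item the dimers of $M$ at all these vertices;
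\item in Case II, the parameters $y_1,\dots,y_k$.
\end{itemize}
Two different detours never meet. So each recorded vertex of $A$ lies on a rise or
on an access path, and is within distance $O(n)$ of the start of a rise. In Case II
the endpoints of a jump leave boundedly many choices for its parameter. It follows
that the starting points of rises $1,\dots,k$ determine the record up to $n^C$
choices. In particular there are at most $n^CR^{kd}$ records.

Call a matching \emph{consistent with $r$} if, for each $1\le i\le k$, the set of
$p$ for which $U_{i,p}$ is anomalous is nonempty and lies within distance $2n^2$ of
the recorded start of rise $i$. By the preceding paragraph,
\begin{equation}\label{decode}
\text{any given matching is consistent with at most $n^C$ records.}
\end{equation}

Let $\cM_r^0$ be the set of closable matchings that are consistent with $r$ and have
the holes of $M^*$, which are specified by $r$. Let $E_r$ be the event that some
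list of parameters leads to success with record $r$. This list is unique. In
Case II it is recorded. In Case I, different numbers of steps along an infinite
orbit give different endpoints.

\begin{lemma}\label{flip}
We have $\PP(E_r)\le Ce^{2(k+1)\eps n}\,\hat\mu(\cM_r^0)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: $M^*$ is consistent with $r$.}
No box is anomalous for $M$. So a box $U_{i,p}$ that is anomalous for $M^*$ has a
flipped edge in its boundary. By \eqref{geometry} this edge belongs to rise $i$,
and $p$ is within distance $2n^2$ of the start of that rise.

Conversely, take $p$ to be the position of that start. No flipped edge is a side
edge of $U_{i,p}$, since the rise has diameter $O(n)$. The flipped paths have a net
total of one upward crossing of the lower boundary of $\Sigma_i$, and all crossings
take place at bottom edges of this box. Thus $\sigma(M^*)=\sigma(M)$ and
$\Phi(M^*)=\Phi(M)\pm1$. The box is anomalous for $M^*$.

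\textbf{Step 2: changing the guides.}
Suppose that an extracted segment from $x$ to $x'\neq x$ follows an orbit of the
guide $N$. Flipping adds the edges of its arcs to $M$; remove these edges from $N$.
Flipping removes from $M$ the dimers at the interior vertices of the segment; add
these dimers to $N$. We obtain a matching $N^*$ with holes $x'$ and $M(x)$. Leave
unused guides unchanged.

Given $r$, the map from $M$ and the guides to $M^*$ and the modified guides is
injective on $E_r$. Indeed, we recover the segment by starting at $M(x)$ and
following edges of $M^*$ and $N^*$ alternately until we reach $x'$. All other
changes are recorded. Only boundedly many edges are created or deleted, so the
total weight changes by a bounded factor.

\textbf{Step 3: the cost of the guides.}
A modified level guide lies in a set of mass $G(x',M(x))\le C$. For a rising guide,
\eqref{decay}, \eqref{rise} and regularity bound the corresponding mass by
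$$
G^{\mu'}(x',M(x))\le Ce^{-h'\cdot(\bar x'-\bar x)}
\le Ce^{\eps n+2\eta|h'|n}\le Ce^{2\eps n}.
$$
There are $k+1$ rising guides. The joint law of $M$ and the guides is bounded by a
constant times a product of copies of $\mu$ and $\mu'$. The lemma follows.
\end{proof}

\subsection{Closing the gaps in Case II}
In Case II the matching $M^*$ still has holes at both ends of each jump. We remove
them without changing the anomalous boxes. For $0\le i\le k$, let $\cM_r^i$ be the
set of closable matchings consistent with $r$ whose holes are $a_0$, $b_k$, and
$b_{j-1},a_j$ for $i<j\le k$.

\begin{lemma}\label{close}
In Case II, for $1\le i\le k$,
$$
G(a_*,y_i)\,\hat\mu(\cM_r^{i-1})\le C\hat\mu(\cM_r^{i})+CR^de^{-n/10}.
$$
\end{lemma}

\begin{proof}
Write $x=x_{i-1}$, $b=b_{i-1}$, $a=a_i$ and $y=y_i+\bar x$. There are edges $e$
from $x$ to $b$ and $f$ from $a$ to $y$. The left-hand side is the
$\hat\mu\otimes\hat\mu$-mass of the pairs $(M,N)$ in which $M\in\cM_r^{i-1}$ and
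$N$ has the holes $x,y$. In $M\triangle N$, two paths start at $x$ and $b$, and two
paths end at $y$ and $a$. They are finite by Lemma~\ref{caseII}.

\textbf{Step 1: discarding vertical excursions.}
Suppose that an edge $g$ lies on the path starting at $x$ or at $b$. Apply (E2) to
this path. Both $x$ and $b$ are now holes of the same matching, and we add $e$ to
it. The second matching is left with the holes $a_g,y$, and the first has at most
$2k+2$ holes. By Lemma~\ref{caseII}, the pairs in question have mass at most
$CG(a_g,y)$. If $z(a_g)\ge in+n/5$, this is at most $Ce^{-n/10}$ by \eqref{decay}
and \eqref{geometry}.

Symmetrically, the pairs for which $g$ lies on the path ending at $y$ or at $a$
have mass at most $CG(x,b_g)$. If $z(a_g)\le in-n/5$, this is again at most
$Ce^{-n/10}$. We discard the pairs for which one of these two events occurs for
some $g$ with $a_g\in\Lambda$. Their total mass is at most $CR^de^{-n/10}$.

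\textbf{Step 2: exchanging a horizontal path.}
For a remaining pair, neither of the paths from $x$ and $b$ can end at $a_j$ with
$j>i$, because $a_j\in\Lambda$ is too high. So they end at two distinct vertices of
$\{a_0,a,y\}$, and at least one of them ends at $a$ or $y$. Exchange such a path.
Now $x,b$ are holes of the same matching, and so are $a,y$. Add $e$ and $f$
accordingly. The second matching becomes perfect, and the first loses exactly the
holes $b$ and $a$.

Both exclusions of Step 1 apply to the exchanged path. Its edges in $\Lambda$
therefore have height within $n/5+O(1)$ of $in$, and none of them meets a box. So
the first matching is still consistent with $r$, and it belongs to $\cM_r^i$. The
map is at most four-to-one and changes the total weight by the factor $w(e)w(f)$.
\end{proof}

\subsection{Proof of the confinement theorem}
\begin{proof}[Proof of Theorem~\ref{conf}]
In Case I, put $\Pi(r)=1$ and $\cM_r=\cM_r^0$. In Case II, put
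$\Pi(r)=\prod_{i=1}^kG(a_*,y_i)$ and $\cM_r=\cM_r^k$.

Sum the bound of Lemma~\ref{success} over all lists of parameters, with the weights
$\Pi$. There are $R^k$ lists in Case I, and in Case II we use Lemma~\ref{caseII}(3).
In both cases
\begin{equation}\label{lower}
\sum_r\Pi(r)\,\PP(E_r)\ge cR^{k/2}=cR^{d+1/2}.
\end{equation}

On the other hand, Lemma~\ref{flip}, followed in Case II by $k$ applications of
Lemma~\ref{close}, gives
$$
\Pi(r)\,\PP(E_r)\le Ce^{2(k+1)\eps n}\big(\hat\mu(\cM_r)+R^de^{-n/10}\big).
$$
Every matching in $\cM_r$ has exactly two holes, namely $a_0$ and a vertex of
$\Lambda$. By \eqref{decode} and \eqref{decay},
$$
\sum_r\hat\mu(\cM_r)\le n^C\sum_{b\in B\cap\Lambda}G(a_0,b)\le n^CR^d .
$$
There are at most $n^CR^{kd}$ records. By \eqref{param}, $R^{kd}e^{-n/10}\le1$ and
$e^{2(k+1)\eps n}\le CR^{1/4}$. Hence
$$
\sum_r\Pi(r)\,\PP(E_r)\le n^CR^{d+1/4}.
$$
Since $R$ grows exponentially in $n$, this contradicts \eqref{lower}. Thus $\mu$ is
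confining at $t\xi\in\cK(s)$.
\end{proof}

\section{The differentiability result}\label{secfinal}

\subsection{Confinement forces an integer current}

\begin{proposition}\label{quant}
Suppose that an equilibrium state $\mu$ for $h_0$ is confining at $h_0$. Then
$s(\mu)\in\Z^d$, and $P$ is affine with gradient $s(\mu)$ in a neighbourhood of
$h_0$.
\end{proposition}

\begin{proof}
\textbf{Step 1: decay on large tori.}
Translating the sets in the definition of confinement gives a finite set $S_a$ for
each $a\in A$. The defining inequalities hold uniformly for $h$ in a small ball
around $h_0$. We work with the weights $w_h$, for which $\mu$ is still Gibbs. For
large $L$, identify a neighbourhood of $S_a$ with its image in $\Gamma_L$.

Let $M$ be a matching of $\Gamma_L$ with holes $a$ and $b\notin S_a$, and let $N$ be
a sample of $\mu$. Follow the path of $M\triangle N$ backwards from $a$. It cannot
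terminate in $S_a$, so it reaches a first edge $g\in\partial S_a$. Operation (E2)
changes only edges with an endpoint in $S_a$, and it is at most two-to-one for fixed
$g$. It gives
\begin{equation}\label{simon}
G_{L,h}(a,b)\le2\sum_{g\in\partial S_a}w_h(g)\,G^\mu_h(a,b_g)\,G_{L,h}(a_g,b).
\end{equation}
The coefficients have sum less than one. Iterating and using
Proposition~\ref{apriori}, we obtain
\begin{equation}\label{expdecay}
G_{L,h}(a,b)\le Ce^{-c\operatorname{dist}(a,b)},
\end{equation}
uniformly in large $L$ and in $h$ near $h_0$.

\textbf{Step 2: comparison with $\mu$.}
Let $M$ be a random perfect matching of $\Gamma_L$ in the field $h$, and let $N$ be
an independent sample of $\mu$. Fix $e\in E_0$, and compare $M$ and $N$ in the ball
of radius $L/4$. If the component of $e$ is a cycle inside this ball, exchanging it
preserves the measure and moves $e$ to the other matching. Such configurations
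contribute zero to $\PP(e\in M)-\mu(e\in N)$. Otherwise $e$ is absent from
$M\triangle N$, or the path from $e$ reaches a first edge $f$ in the boundary of
the ball. By (E3), \eqref{expdecay} and Proposition~\ref{apriori},
\begin{align*}
|\PP(e\in M)-\mu(e\in N)|
&\le C\sum_fG_{L,h}(a_e,b_f)\,G^\mu_h(a_f,b_e)\\
&\le CL^d\,e^{-cL}\,e^{C|h-h_0|L}.
\end{align*}
After shrinking the ball of fields, we have uniformly on it
\begin{equation}\label{grad}
\nabla P_L(h)=L^{1-d}\,\E_{L,h}\,\omega=s(\mu)+O(e^{-cL}).
\end{equation}
Since $P_L\to P$, the function $P$ is affine there, with gradient $s(\mu)$.

\textbf{Step 3: integrality.}
The vector $\omega$ is integral because each cell has equally many vertices of the
two colours. For each coordinate $j$,
$$
\partial_{h_j}\E_{L,h}\,\omega_j=L\Var_{L,h}(\omega_j).
$$
By \eqref{grad} and the mean value theorem, this variance is exponentially small at
some point of the ball. The mean of an integer random variable is within one
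standard deviation of an integer. Writing $\rho=s_j(\mu)$, we conclude that
$\operatorname{dist}(\rho L^{d-1},\Z)\to0$ as $L\to\infty$ through all integers.

Taking the $(d-1)$-st finite difference in $L$ gives $(d-1)!\,\rho\in\Z$. Thus
$\rho$ is rational, and so $\rho L^{d-1}\in\Z$ for all large $L$. Choosing $L$
coprime to the denominator of $\rho$ shows that $\rho\in\Z$.
\end{proof}

\subsection{Proofs of the main statements}
\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\ent$ is not differentiable at $s\in\inte\cN$. By Theorem~\ref{conf}
and Proposition~\ref{quant}, the pressure is affine with an integer gradient near
some $h_0\in\cK(s)$. Since $s$ is a subgradient of $P$ at $h_0$, it equals this
gradient. Hence $s\in\Z^d$, and $\cK(s)$ contains a neighbourhood of $h_0$. The last
assertion holds because a concave function that is differentiable on an open set is
of class $C^1$ there.
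\end{proof}

\begin{proof}[Proof of Corollary~\ref{cubic}]
Let the even sublattice act, and take $A_0=\{0\}$ and $B_0=\{e_1\}$. The mean current
of Theorem~\ref{main} is the expected position of the partner of the origin, minus
$e_1$. Its exceptional values thus correspond to integer vectors with odd coordinate
sum. No such vector satisfies $|s_1|+\dots+|s_d|<1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{stiff}]
The convex function $f_L(t)=P_L(h+t\xi)$ satisfies
$f_L''(t)=L^{2-d}\Var_{L,h+t\xi}(\xi\cdot\omega)$. Therefore the quantity in the
statement is
$$
f_L'(1)-f_L'(-1)\ge f_L(1)+f_L(-1)-2f_L(0).
$$
The right-hand side tends to $P(h+\xi)+P(h-\xi)-2P(h)$. This limit is positive,
because $\cK(s)=\{h\}$ gives $P(h\pm\xi)>P(h)\pm\xi\cdot s$.
\end{proof}

\section{The a priori bound}\label{secbound}

\subsection{Joining two pairs of holes}
On a finite weighted bipartite graph, allow uncovered vertices, called
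\emph{monomers}, with weight $\alpha\ge0$. Let $Z$ be the resulting partition
function. Let $Z(a)$, $Z(b)$ and $Z(a,b)$ be the partition functions with the
indicated vertices removed.

\begin{lemma}\label{glue}
For $a\in A$, $b\in B$ and every edge $e$,
$$
Z(a)Z(b)\le Z(a,b)\,Z,\qquad w(e)\,Z(a,b_e)\,Z(a_e,b)\le3\,Z(a,b)\,Z .
$$
\end{lemma}

\begin{proof}
Regard a monomer as a half-edge that covers one vertex, and reserve the word hole
for removed vertices. Paths of $M\triangle N$ may now also start or end with a
half-edge.

If $M$ has the hole $a$ and $N$ has the hole $b$, the path ending at $b$ must start
with a half-edge. Exchanging it is an injection that proves the first inequality.

The second inequality is immediate if $a=a_e$ or $b=b_e$, since
$w(e)Z(a_e,b_e)\le Z$. Otherwise let $M$ have the holes $a,b_e$ and $N$ the holes
$a_e,b$. The path starting at $a_e$ ends at $a$, at $b$, or with a half-edge.
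Exchange it and add $e$ to $M$. In these three cases the resulting hole sets are
$$
(\emptyset,\{a,b\}),\qquad(\{a,b\},\emptyset),\qquad(\{a\},\{b\}).
$$
The map is injective in each case, so the left-hand side is at most
$2Z(a,b)Z+Z(a)Z(b)$.
\end{proof}

\subsection{Proof of the bound}
\begin{proof}[Proof of Proposition~\ref{apriori}]
We absorb $h$ into $w$. All constants below depend only on $\Gamma$ and on upper and
lower bounds for the weights.

Fix $a^\circ\in A$ and $b^\circ\in B$. Add to $\Gamma$ an edge from $a^\circ+p$ to
$b^\circ+p$ for every $p\in\Z^d$, with weight $\lambda\ge0$. Allow monomers with
weight $\alpha\ge0$. Let $P_L(\alpha,\lambda)$ be the pressure of this model on the
torus, and let $G_L(a,b)=Z(a,b)/Z$. By \eqref{q} and Birkhoff's theorem on doubly
stochastic matrices, $\Gamma_1$ has a perfect matching. Hence
$P_L(1,1)-P_L(0,0)\le C$. By convexity in $(\log\alpha,\log\lambda)$, the expected
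number of monomers and new edges per cell is at most $C/\log(1/\lambda_0)$ when
$\alpha,\lambda\le\lambda_0$. Fix $\lambda_0$ such that this number is less than
$1/2$, and assume $\alpha,\lambda\le\lambda_0$.

\textbf{Step 1: a strongly connected graph.}
Let $\pi(e)$ be the probability that the original edge $e$ is occupied. Form a
directed graph on the vertices of $\Gamma_1$. Every edge $e$ gives an arc from $b_e$
to $a_e$. It also gives the opposite arc if $\pi(e)\ge1/(2|E_0|)$.

Suppose that a nonempty proper vertex set $X$ has no outgoing arc. Every edge of
$\partial X$ then has $a_e\in X$ and $\pi(e)<1/(2|E_0|)$. Counting with $q$ gives
$$
|X\cap A|-|X\cap B|=\sum_{e\in\partial X}q(e)>0 .
$$
Counting with $\pi$ shows that the same integer is less than
$\sum_{e\in\partial X}\pi(e)+1/2\le1$. This is impossible, so the directed graph is
strongly connected.

Since $w(e)G_L(a_e,b_e)=\pi(e)$, we can apply Lemma~\ref{glue} repeatedly along a
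directed path of bounded length. We find that for all $a\in A$ and $b\in B$ there is
a translate $b+p$ with $G_L(a,b+p)\ge c$.

\textbf{Step 2: the bound on the torus.}
For an original edge $e$, put $g_e(p)=w(e)G_L(a_e,b_e+p)/3$. Lemma~\ref{glue} gives
$g_e(p)g_e(p')\le g_e(p+p')$. Thus
$$
g_e(p)^L\le g_e(Lp)=g_e(0)\le1 .
$$
Given $a$ and $b$, choose original edges $e$ at $a$ and $f$ at $b$. By Step 1 there
is $p$ with $G_L(a_f,b_e+p)\ge c$. Lemma~\ref{glue} now gives
$$
c\,w(f)\,G_L(a,b)\le3\,G_L(a,b_e+p)\le 9/w(e).
$$
Therefore $G_L\le C$.

\textbf{Step 3: the pressure.}
We have $\partial_\lambda P_L=G_L(a^\circ,b^\circ)\le C$. There are equally many
monomers of the two colours. So, for $\alpha>0$,
$$
\sum_{a\in A_0}\frac{Z(a)}{Z}=\sum_{b\in B_0}\frac{Z(b)}{Z}
=\tfrac12\,\partial_\alpha P_L .
$$
By Lemma~\ref{glue}, the square of this number is at most $C$. It follows that
\begin{equation}\label{lip}
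P_L(0,0)\le P_L(\alpha,\lambda)\le P_L(0,0)+C(\alpha+\lambda).
\end{equation}

For $\alpha>0$, changing boundary conditions affects the logarithm of the partition
function by $O(L^{d-1})$. Thus $P_L(\alpha,\lambda)$ converges to the variational
pressure of the monomer--dimer model. Let $P^\lambda$ be the variational pressure
for perfect matchings of the enlarged graph, so that $P^0=P(h)$. As $\alpha\to0$,
the monomer density of the maximizers tends to zero. By upper semicontinuity of
entropy, their pressure decreases to $P^\lambda$. Now \eqref{lip} gives
$P_L(0,0)\to P^0$ and
\begin{equation}\label{upper}
P^\lambda\le P^0+C\lambda .
\end{equation}

\textbf{Step 4: equilibrium states.}
Let $\mu$ be an equilibrium state. Partition the vertices, according to their
positions, into cubes of side $m$. Sample $M$ from $\mu$, and keep the dimers that
join different cubes. Let $W$ be the set of remaining vertices in a cube $Q$. By the
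Gibbs property, the fillings of these sets are conditionally independent weighted
perfect matchings. Resample them independently, with the new edges allowed, and
apply a uniform random translation in $[0,m)^d$.

Write $Z_\lambda(W)$ for the partition function of perfect matchings of $W$. The
chain rule for entropy shows that the resampling increases $\cF$ by
$m^{-d}\,\E\log(Z_\lambda(W)/Z_0(W))$. By \eqref{upper}, this is at most
$C\lambda$. There are finitely many possible sets $W$, so differentiation at
$\lambda=0$ gives
$$
m^{-d}\sum_{p}\E\,\frac{Z_0(W\setminus\{a^\circ+p,\,b^\circ+p\})}{Z_0(W)}\le C .
$$
Here a term is understood to vanish unless both vertices lie in $W$. The $p$-th
expectation is the $\hat\mu$-mass of the matchings with holes
$a^\circ+p,\,b^\circ+p$ that can be made perfect by a change inside $Q$.

Fix $\ell$, and retain only those $p$ for which $Q$ contains the ball of radius
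$\ell$ around $a^\circ+p$. Letting $m\to\infty$ bounds by $C$ the mass of the
matchings with holes $a^\circ,b^\circ$ that can be made perfect within distance
$\ell$ of $a^\circ$. Letting $\ell\to\infty$ gives $G^\mu(a^\circ,b^\circ)\le C$.
\end{proof}

\end{document}
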